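\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\disc}{\mathbf{disc}}
\newcommand{\indisc}{\mathbf{indisc}}
\newcommand{\Ax}{\operatorname{Ax}}

\title[The Nielsen--Schreier theorem and the axiom of choice]{The equivalence of the Nielsen--Schreier theorem and the axiom of choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Nielsen--Schreier theorem, which states that every subgroup of a free group is free, is equivalent to the axiom of choice. This strengthens Howard's theorem that it implies choice for families of finite sets. The equivalence holds one index set at a time, and it holds in every elementary topos with a natural numbers object. The corresponding theorems for abelian groups, for Lie algebras, and for modules over any one principal ideal domain which is not a field, are also equivalent to choice. Fields are an exception. We construct a model of ZF in which countable choice fails, although over every well-orderable field each subspace of a vector space with a basis has a basis.
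\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Nielsen--Schreier theorem (hereafter NS) \cite{Nie21,Sch27} states that every subgroup of a free group is free. Its usual proofs select a spanning tree, a set of coset representatives or a well-ordering, and so depend on the axiom of choice (hereafter AC). In 1962, L\"auchli \cite{Lau62} showed that some choice is unavoidable.

Howard \cite{How85} later proved that NS implies choice for families of non-empty finite sets. Kleppmann and Tachtsis showed that NS follows neither from the ordering principle nor from the Boolean prime ideal theorem \cite{Kle15,Kle16,Tac18}, and Swan \cite{Swa22} studied its dependence on choice in homotopy type theory. Full AC has been derived from stronger statements, in which the basis of the subgroup must satisfy extra conditions relative to the basis of the ambient group \cite{How85,Kle15}. These works leave open whether NS itself implies AC, and to our knowledge the question has remained open. The same question arises for subgroups of free abelian groups, where Kleppmann \cite{Kle16} obtained choice for families of pairs.

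In this paper we answer both questions affirmatively. We phrase the argument for groups in the language of Hughes and Miranda's axiomatisation of the $2$-category of small categories \cite{HM24}. There, indiscrete categories are used to exchange AC for a statement about fully faithful functors. We show that a basis of a free group supplies a fragment of that categorified statement, and that this fragment suffices to split any surjection.

\subsection{Outline of main results}

All of our results concern the following property.

\begin{definition}\label{def:schreier}
A variety of algebras has the \emph{Schreier property} if every subalgebra of a free algebra is free.
\end{definition}

Over Zermelo--Fraenkel set theory without choice (ZF), we prove the following.
\begin{enumerate}
\item The Schreier property for groups is equivalent to AC (Theorem~\ref{thm:main}). More precisely, choice holds for families indexed by a given set $I$ if and only if every subgroup of index $I+1$ in a free group is free (Theorem~\ref{thm:local}).
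\item AC is also equivalent to the Schreier property for abelian groups (Theorem~\ref{thm:abelian}), for modules over any given principal ideal domain which is not a field (Theorem~\ref{thm:modules}), and for Lie algebras or non-associative algebras over any given field (Theorem~\ref{thm:algebras}).
\item For groups and abelian groups, the equivalence holds in every elementary topos with a natural numbers object (Theorem~\ref{thm:topos}).
\item The Schreier property for vector spaces, over all well-orderable fields at once, does not imply even countable choice (Theorem~\ref{thm:fields}).
\end{enumerate}

\subsection{Key ideas and techniques}

\subsubsection{Indiscrete groupoids and the categorified axiom of choice}

As in \cite[Section 8]{HM24}, we replace a surjection $e\colon X\to I$ by a fully faithful functor which is surjective on objects. We make each fibre of $e$ indiscrete, and we also give each object a free group of rank two as its group of automorphisms. The resulting groupoid $\X$ maps faithfully to a subgroup $H$ of a free group.

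The automorphisms are what make a basis of $H$ useful. A basis makes $H$ the vertex set of a tree, and two non-commuting translations of a tree single out a vertex. The functor $\X\to H$ therefore descends to $I$, and a section of $e$ can be read off from the descent.

\subsubsection{Connected components}

The linear cases use a simpler form of the same idea. A functor out of a non-empty indiscrete groupoid determines a connected component of its codomain without any choice. We arrange for this component to be a coset of $\pi H$ in a module $H$, or of $H^2$ in an algebra $H$. A basis of $H$ describes such a coset by finitely many elements of $H$, and these involve finitely many elements of $X$.

\subsubsection{Recurrence in symmetric extensions}

For vector spaces we build a model in which every set embeds in a well-ordered union of lines, each ordered like $\Z$ but with no chosen origin. Gaussian elimination works along such lines. The embeddings are added by an iteration of length $\omega_1$, and a recurrence property of the forcing guarantees that no sequence of origins is added with them.

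\section{Notation, conventions and background on free groups}\label{sec:background}

In this section we fix notation and state the published results on which Sections~\ref{sec:groups}--\ref{sec:topos} rely.

\begin{notation}
We work in ZF unless stated otherwise.
\begin{itemize}
\item The fibre of $e\colon X\to I$ over $i$ is $X_i$. A set $I$ is \emph{projective} if every surjection onto $I$ has a section. Thus AC says that every set is projective.
\item $F(A)$ is the group of reduced words on $A$. For a ring $R$, the left module of finite formal linear combinations of elements of $A$ is $R[A]$. An algebraic structure is \emph{free} if it has a basis.
\item $K$ is a \emph{retract} of $K'$ if there are homomorphisms $\iota\colon K\to K'$ and $\rho\colon K'\to K$ with $\rho\iota=1_K$.
\item Groups are regarded as groupoids with one object, and $\disc(I)$ is the discrete groupoid on $I$. Given $e\colon X\to I$, the groupoid $\indisc_I(X)$ has $X$ as its set of objects. It has one arrow from $y$ to $x$ if $e(x)=e(y)$, and none otherwise.
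\end{itemize}
\end{notation}

\subsection{Forms of the axiom of choice}

\begin{prop}\label{prop:HM}
\textup{(\cite[Proposition 8.4]{HM24})} Let $\E$ be a category with finite limits. Every epimorphism in $\E$ has a section if and only if every internal functor which is fully faithful and an epimorphism on objects has a section.
\end{prop}

When $\E$ is a topos, the second condition is the \emph{categorified axiom of choice} for the $2$-category $\mathbf{Cat}(\E)$ \cite[Theorem 8.12]{HM24}.

\begin{prop}\label{prop:MC}
\textup{(\cite{FJ73}, \cite[Theorem 9.1]{Jec73})} Suppose that for every surjection $e\colon X\to I$ there is a function assigning to each $i\in I$ a non-empty finite subset of $X_i$. Then AC holds.
\end{prop}

Proposition~\ref{prop:MC} depends on the axiom of foundation and the absence of atoms. We use it only in Theorems~\ref{thm:modules} and~\ref{thm:algebras}.

\subsection{Trees and transversals}

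The \emph{Cayley tree} of $F(B)$ has vertex set $F(B)$, with an edge between $v$ and $vb$ for each $b\in B$. The group acts on it by left multiplication, freely on vertices.

\begin{prop}\label{prop:axis}
\textup{(\cite[Section I.6.4]{Ser80})} Let $g\neq 1$ in $F(B)$. The vertices which $g$ moves by the least distance form a line $\Ax(g)$, infinite in both directions, along which $g$ acts by a non-zero translation.
\end{prop}

Explicitly, if $g$ is the reduced word $ucu^{-1}$ with $c$ cyclically reduced, then $\Ax(g)$ is the line through the vertices $uc^n$ for $n\in\Z$. We order $\Ax(g)$ in the direction of the translation. Left multiplication by $k$ is then an order isomorphism $\Ax(g)\to\Ax(kgk^{-1})$.

\begin{prop}\label{prop:schreier}
\textup{(\cite{Sch27}, \cite[Section I.3]{LS77})} Let $H\leq F(A)$. Suppose that $T\subseteq F(A)$ is closed under initial segments of reduced words, and contains exactly one element $\overline{g}$ of each coset $Hg$. Then the elements $ta(\overline{ta})^{-1}$ different from $1$, for $t\in T$ and $a\in A$, form a basis of $H$.
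\end{prop}

The proofs of Propositions~\ref{prop:axis} and~\ref{prop:schreier} are computations with finite words, and use no choice.

\section{Free groups}\label{sec:groups}

Under AC, a fully faithful functor $q$ which is surjective on objects is an equivalence. Every functor out of its domain then factors through $q$ up to isomorphism; compare the discussion of anafunctors in \cite[Remark 8.6]{HM24}. In this section we show that certain functors into free groups factor in this way without any choice, and we then recover AC from such a factorisation.

\begin{definition}\label{def:descend}
Let $e\colon X\to I$ be a surjection and let $\Phi=F(\{a,b\})$, where $a$ and $b$ are two new letters. Put
$$\X=\indisc_I(X)\times\Phi,\qquad \I=\disc(I)\times\Phi .$$
An arrow $y\to x$ of $\X$ is a triple $(x,w,y)$ with $e(x)=e(y)$ and $w\in\Phi$, and composition is given by $(x,w,y)(y,w',z)=(x,ww',z)$. The functor $q\colon\X\to\I$ induced by $e$ is fully faithful and surjective on objects.

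A functor $\varphi\colon\X\to K$ to a group \emph{descends} if it is naturally isomorphic to $\psi q$ for some functor $\psi\colon\I\to K$. Equivalently, there is a function $h\colon X\to K$ such that
$$h_x^{-1}\,\varphi(x,w,y)\,h_y$$
depends only on $w$ and $e(x)$.
\end{definition}

\subsection{From bases to descent}

\begin{lem}\label{lem:basepoint}
There is a function $\beta$, from the set of non-commuting pairs in $F(B)$ to $F(B)$, such that for all $k\in F(B)$,
$$\beta(kgk^{-1},kg'k^{-1})=k\,\beta(g,g').$$
\end{lem}

\begin{proof}
Let $g,g'$ be a non-commuting pair, and let $S$ be the set of vertices of $\Ax(g)$ at least distance from $\Ax(g')$. We claim that $S$ is finite. If the axes are disjoint, then $S$ is a single vertex, because the graph is a tree. Otherwise $S=\Ax(g)\cap\Ax(g')$, which is connected. If it were infinite, it would contain a ray $v_0,v_1,\dots$. There would then be integers $r,r'$ with $gv_n=v_{n+r}$ and $g'v_n=v_{n+r'}$ for all large $n$. Hence $gg'v_n=g'gv_n$ for large $n$. The action on vertices is free, so $gg'=g'g$, a contradiction.

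Let $\beta(g,g')$ be the first vertex of $S$ in the order of $\Ax(g)$. Left multiplication by $k$ is an isometry which takes the ordered axes of $g$ and $g'$ to those of their conjugates. This gives the required equation.
\end{proof}

\begin{prop}\label{prop:descent}
If $K$ is a retract of a free group, then every faithful functor $\varphi\colon\X\to K$ descends.
\end{prop}

\begin{proof}
Suppose first that $K=F(B)$. By faithfulness, $\varphi(x,a,x)$ and $\varphi(x,b,x)$ do not commute, so we may define
$$h_x=\beta\big(\varphi(x,a,x),\varphi(x,b,x)\big).$$
Let $x,y$ lie in the same fibre, and put $k=\varphi(x,1,y)$. For all $w\in\Phi$ we have
$$\varphi(x,w,x)\,k=\varphi(x,w,y)=k\,\varphi(y,w,y).$$
Lemma~\ref{lem:basepoint} therefore gives $h_x=kh_y$, and so
$$h_x^{-1}\varphi(x,w,x)h_x=h_x^{-1}\varphi(x,w,y)h_y=h_y^{-1}\varphi(y,w,y)h_y .$$
Thus the middle term depends only on $w$ and the fibre.

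In general, let $\iota\colon K\to F(B)$ have a retraction $\rho$. The functor $\iota\varphi$ is faithful, so it descends. Hence so does $\rho\iota\varphi=\varphi$.
\end{proof}

\subsection{From descent to sections}

Let $F=F(X+\{a,b\})$ act on the right of the set $I+\{*\}$ as follows. A letter $x\in X$ acts as the transposition of $*$ and $e(x)$, while $a$ and $b$ act trivially. Write $H_e$ for the stabiliser of $*$. Since $e$ is surjective the action is transitive, so the set of cosets of $H_e$ is in bijection with $I+\{*\}$. The formula
$$\varphi_e(x,w,y)=xwy^{-1}$$
defines a faithful functor $\varphi_e\colon\X\to H_e$.

\begin{prop}\label{prop:section}
Let $K\leq H_e$ contain all values of $\varphi_e$. If $K$ is a retract of a free group, then $e$ has a section.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:descent}, the functor $\varphi_e\colon\X\to K$ descends. Let $h\colon X\to K$ be as in Definition~\ref{def:descend}. For $x,y\in X_i$ we have
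$$h_x^{-1}xy^{-1}h_y=h_x^{-1}\varphi_e(x,1,x)h_x=1 .$$
Hence $u_i=h_x^{-1}x\in F$ is independent of $x\in X_i$. Since $h_x$ fixes $*$, the element $u_i$ sends $*$ to $i$, and so it does not fix $i$. Every letter outside $X_i$ fixes $i$. Therefore some letter of $X_i$ occurs, with exponent $\pm1$, in the reduced word $u_i$. Sending $i$ to the leftmost such letter defines a section of $e$.
\end{proof}

We say that a subgroup has \emph{index $I+1$} if its set of right cosets is in bijection with $I+\{*\}$.

\begin{thm}\label{thm:local}
For any set $I$, the following are equivalent.
\begin{enumerate}
\item $I$ is projective.
\item Every subgroup of index $I+1$ in a free group is free.
\item Every subgroup of index $I+1$ in a free group is a retract of some free group.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Proposition~\ref{prop:section} with $K=H_e$.

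The remaining implication is the classical argument. Let $H\leq F(A)$ have index $I+1$, and let $d(v)$ be the least length of a word in the coset $v$. The cosets other than $H$ are in bijection with $I$. By (1), we may choose for each such $v$ an element $y_v\in A\cup A^{-1}$ with $d(vy_v^{-1})=d(v)-1$. Define $t(H)=1$ and $t(v)=t(vy_v^{-1})y_v$ by recursion on $d(v)$. Then $t(v)$ is a word of length $d(v)$ representing $v$, so it is reduced. These words are closed under initial segments, and Proposition~\ref{prop:schreier} gives a basis of $H$.
\end{proof}

\begin{cor}
Countable choice holds if and only if every subgroup of countably infinite index in a free group is free.
\end{cor}

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item The axiom of choice.
\item Every subgroup of a free group is free.
\item Every normal subgroup of a free group is free.
\item The kernel of any homomorphism between free groups is a retract of some free group.
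\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thm:local} shows that (1) implies (2), and the implications from (2) to (3) and from (3) to (4) are immediate. Assume (4), and let $e\colon X\to I$ be a surjection. Let $K$ be the kernel of the homomorphism $F\to F(I)$ which sends $x$ to $e(x)$ and sends $a,b$ to $1$. Then $K$ contains the values of $\varphi_e$. The action of $F$ on $I+\{*\}$ factors through $F(I)$, so $K\leq H_e$. By Proposition~\ref{prop:section}, $e$ has a section.
\end{proof}

\begin{remark}
Omitting $\Phi$ from the construction leaves the subgroup of $F(X)$ generated by the elements $xy^{-1}$ with $e(x)=e(y)$. Subgroups of this kind are used in \cite{Kle16} to obtain choice for finite sets. A basis of this subgroup does not yield a section in general. If $\Z$ acts freely and transitively on each fibre, then the elements $(x+1)x^{-1}$ form a basis, and Proposition~\ref{prop:model} gives such a family with no section.
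\end{remark}

\section{Free modules and free algebras}\label{sec:linear}

In Section~\ref{sec:groups}, a fibre $X_i$ determined a conjugacy class of pairs in a subgroup, and a basis selected a member of that class. In this section the conjugacy class is replaced by a coset.

\subsection{Modules}

\begin{thm}\label{thm:abelian}
The Schreier property for abelian groups is equivalent to AC.
\end{thm}

\begin{proof}
Assume AC and let $H\leq\Z[A]$. Well-order $A$. For each $a$ which is the greatest element of the support of some member of $H$, choose such a member whose coefficient at $a$ is positive and as small as possible. By the usual argument with division and transfinite induction, these elements form a basis.

Conversely, assume the Schreier property. We construct a choice function on the set $\mathcal S$ of non-empty subsets of a set $X$. Write $\epsilon$ for the sum of the coefficients of a formal linear combination. In the free abelian group
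$$\bigoplus_{S\in\mathcal S,\ m\geq2}\Z[S],$$
let $H$ consist of the elements whose $(S,m)$-component $z$ satisfies $\epsilon(z)\equiv0 \pmod m$ for all $(S,m)$. Let $B$ be a basis of $H$.

Fix $(S,m)$, and regard the elements of $S$ as generators of that summand. For $x,y\in S$, both $mx$ and $x-y$ lie in $H$. Hence the coset $mx+mH$ in $H$ is independent of $x\in S$. It has a unique member whose coordinates with respect to $B$ all lie in $\{0,\dots,m-1\}$. This member has the form $m(x+h)$ with $h\in H$. Dividing it by $m$ and taking the $(S,m)$-component gives $z_{S,m}\in\Z[S]$ with
$$\epsilon(z_{S,m})\equiv1\pmod m .$$

The integer $n=\epsilon(z_{S,2})$ is odd, and $\epsilon(z_{S,2|n|})=1+kn$ for a unique integer $k$. Thus $z_S=z_{S,2|n|}-kz_{S,2}$ satisfies $\epsilon(z_S)=1$.

We finish as in Blass's treatment of projectivity of free abelian groups \cite{Bla79}. Let $r(S)\subseteq S$ be the set on which $z_S$ attains its greatest coefficient. That coefficient is positive, so $r(S)$ is finite and non-empty. If $r(S)=S$, then $|S|$ divides $\epsilon(z_S)=1$. The sequence $S,r(S),r^2(S),\dots$ therefore stabilises at a singleton, whose element we assign to $S$.
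\end{proof}

Recall that a ring $R$ is \emph{von Neumann regular} if $\pi\in\pi R\pi$ for every $\pi\in R$.

\begin{thm}\label{thm:modules}
Let $R$ be a ring which is not von Neumann regular. If every submodule of a free left $R$-module is a retract of some free module, then AC holds. In particular, for a principal ideal domain $R$ which is not a field, the Schreier property for $R$-modules is equivalent to AC.
\end{thm}

\begin{proof}
Fix $\pi\notin\pi R\pi$ and a surjection $e\colon X\to I$. Let $\epsilon_i\colon R[X]\to R$ be the sum of the coefficients over $X_i$, and put
$$H=\{v\in R[X]\mid \epsilon_i(v)\in R\pi\text{ for all }i\in I\}.$$
Let $\iota\colon H\to R[B]$ have a retraction $\rho$. For $x\in X_i$, write $\iota(\pi x)=\sum_b r_b b$. If $y\in X_i$, then $x-y\in H$ and $\iota(\pi x)-\iota(\pi y)=\pi\,\iota(x-y)$. So the finite set $B_i=\{b\mid r_b\notin\pi R\}$ is independent of $x$.

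Let $T_i$ be the finite set of elements of $X_i$ which lie in the support of $\rho(b)$ for some $b\in B_i$. If $T_i$ were empty, we would have
$$\pi=\epsilon_i(\pi x)=\sum_{b\notin B_i}r_b\,\epsilon_i(\rho(b))\in\pi R\pi .$$
Hence every $T_i$ is non-empty, and Proposition~\ref{prop:MC} gives AC.

A non-zero non-unit $\pi$ of a domain satisfies $\pi\notin\pi R\pi$. The converse for principal ideal domains is the classical theorem on submodules of free modules.
\end{proof}

\subsection{Algebras}

Under AC, the Schreier property holds over any field for the variety of all non-unital, non-associative algebras \cite{Kur47}, and for Lie algebras \cite{Shi53,Wit56}.

\begin{thm}\label{thm:algebras}
Let $k$ be a field. The Schreier property for either of these two varieties of $k$-algebras is equivalent to AC.
\end{thm}

\begin{proof}
Assume the Schreier property, and write the product by juxtaposition. Given a surjection $e\colon X\to I$, let $L$ be the free algebra on $X+\{a\}$. It is graded by the degree in each letter. Let $H\subseteq L$ consist of the elements whose linear part has coefficient sum zero over every fibre $X_i$. Since $H$ contains all products, it is a subalgebra, so it is free on some set $B$. Write $H^2$ for the span of the products of two elements of $H$. Then $B$ maps bijectively onto a basis of the vector space $H/H^2$.

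For $x,y\in X_i$ we have $xa\in H$ and $xa-ya=(x-y)a\in H^2$. So there is a unique $h_i$ in the linear span of $B$ with $h_i-xa\in H^2$ for all $x\in X_i$.

Let $\theta$ be the homomorphism from $L$ to the free algebra on two letters $t,a$ which sends $X_i$ to $t$, fixes $a$, and sends all other letters to $0$. Elements of $\theta(H)$ have linear part in $ka$. Hence elements of $\theta(H^2)$ have no component of bidegree $(1,1)$. The component of $\theta(h_i)$ in this bidegree is therefore $ta\neq0$. It follows that some non-zero homogeneous component of $h_i$ has positive degree in a letter of $X_i$. The letters of $X_i$ with this property form a non-empty finite set, and Proposition~\ref{prop:MC} applies.
\end{proof}

\section{Elementary toposes}\label{sec:topos}

Let $\E$ be an elementary topos with a natural numbers object. A group in $\E$ is free if it is isomorphic to the free group $F(B)$ on an object $B$, and similarly for abelian groups.

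The proofs of Theorems~\ref{thm:main} and~\ref{thm:abelian} define a section from a basis, and a basis from finitely many sections, by explicit formulas of higher-order arithmetic. They use neither replacement nor foundation. The one well-ordering that occurs is obtained from a choice function by Zermelo's argument, which is also higher-order. These proofs are therefore valid in $\E$ whenever $\E$ is Boolean. It remains to remove that assumption, for which we use a standard fact; see \cite[Chapter X]{MRR88}.

\begin{lem}\label{lem:unit}
For every object $A$ of $\E$, the maps $A\to F(A)$ and $A\to\Z[A]$ are monomorphisms.
\end{lem}

\begin{proof}
The second map factors through the first, so it suffices to treat the second. We argue in the internal logic. The group $\Z[A]$ is the group completion of the monoid of finite lists modulo permutation. If $a$ and $a'$ have the same image, then some lists $(a,c_1,\dots,c_n)$ and $(a',c_1,\dots,c_n)$ differ by a permutation of $\{0,\dots,n\}$. Following the cycle of this permutation through $0$ gives a chain of equalities from $a$ to $a'$.
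\end{proof}

\begin{prop}\label{prop:boolean}
If every normal subgroup of $F(\Omega)$ is free, or every subgroup of $\Z[\Omega]$ is free abelian, then $\E$ is Boolean.
\end{prop}

\begin{proof}
We treat $F(\Omega)$; the abelian case is the same. The subobject
$$N=\{g\in F(\Omega)\mid\neg\neg(g=1)\}$$
is a normal subgroup. Let $B$ be a basis of $N$. There is a homomorphism $N\to\Z/2$ sending every element of $B$ to the generator, so $\neg(b=1)$ for all $b\in B$. Hence $B$ is empty and $N$ is trivial.

Write $[p]$ for the generator corresponding to $p\in\Omega$. If $\neg\neg p$, then $[p][\top]^{-1}\in N$, so $[p]=[\top]$. By Lemma~\ref{lem:unit}, $p$ holds.
\end{proof}

\begin{thm}\label{thm:topos}
For an elementary topos $\E$ with a natural numbers object, the following are equivalent.
\begin{enumerate}
\item Every epimorphism in $\E$ has a section.
\item $\mathbf{Cat}(\E)$ satisfies the categorified axiom of choice.
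\item Every subgroup of a free group in $\E$ is free.
\item Every normal subgroup of a free group in $\E$ is free.
\item Every subgroup of a free abelian group in $\E$ is free abelian.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (1) and (2) is Proposition~\ref{prop:HM}. Condition (1) makes $\E$ Boolean by Diaconescu's theorem \cite{Dia75}, and each of (3), (4) and (5) does so by Proposition~\ref{prop:boolean}. We may therefore assume that $\E$ is Boolean, and apply the proofs of Theorems~\ref{thm:main} and~\ref{thm:abelian}.
\end{proof}

In particular, NS may replace the axiom of choice in Lawvere's elementary theory of the category of sets, as presented in \cite[Definition 1.1]{HM24}.

\section{Vector spaces}\label{sec:fields}

Theorem~\ref{thm:modules} excludes fields. In this section we show that the exclusion is necessary.

By a \emph{line} we mean a non-empty set with a free and transitive action of $\Z$. A line is linearly ordered by declaring $t<t+j$ for $j>0$. Each of its points $t$ also determines a well-ordering of it, namely $t,t+1,t-1,t+2,\dots$. The next result is proved in Appendix~\ref{appendix}.

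\begin{prop}\label{prop:model}
If ZF is consistent, then it is consistent with ZF that there is a sequence of lines $(X_n)_{n\geq0}$, with $X_0=\Z$, which has the following properties.
\begin{enumerate}
\item The product $\prod_nX_n$ is empty.
\item There is a sequence of injections $X_1\times\dots\times X_n\to X_n$, for $n\geq1$.
\item Every set injects into $\coprod_n\lambda\times X_n$ for some ordinal $\lambda$.
\end{enumerate}
\end{prop}

The following proof adapts the minimal span bases of coding theory \cite{KS95}.

\begin{thm}\label{thm:fields}
If ZF is consistent, then it is consistent with ZF that countable choice fails and that $k$-vector spaces have the Schreier property for every well-orderable field $k$.
\end{thm}

\begin{proof}
Assume the three properties in Proposition~\ref{prop:model}. Countable choice fails by (1). Fix a well-ordering of $k$, and let $H\leq k[A]$. By (3) we may enlarge $A$ and suppose that $A=\coprod_n\lambda\times X_n$. This is a union of lines indexed by pairs $(n,\xi)$. We well-order the lines lexicographically, and order $A$ first by line and then by position along the line. Write $A_{\leq n}=\coprod_{m\leq n}\lambda\times X_m$.

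A point of $X_n$ determines a well-ordering of $X_n$. By (2) it then determines a point of $X_1\times\dots\times X_n$, and hence well-orderings of all $X_m$ with $m\leq n$. Thus each $t\in\lambda\times X_n$ determines a well-ordering $\prec_t$ of $k[A_{\leq n}]$.

For $v\neq0$, call the greatest element $t$ of its support the \emph{leading term} of $v$. The \emph{width} of $v$ is the greatest $j\geq0$ such that $t-j$ lies in its support. Suppose that $t\in\lambda\times X_n$ is the leading term of some member of $H$. All such members lie in $k[A_{\leq n}]$. Among those of least width, let $v_t$ be the $\prec_t$-least.

The vectors $v_t$ have distinct leading terms, so they are linearly independent. Let $v\in H$ have leading term $t$ and width $j$. Then $v_t$ has width at most $j$. Subtract from $v$ the multiple of $v_t$ which cancels the coefficient at $t$. The result is zero, or has its leading term on an earlier line, or has its leading term on the same line and has width less than $j$. By induction on the line and then on the width, the vectors $v_t$ span $H$.
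\end{proof}

\section{Conclusions and future directions}

We have shown that the Nielsen--Schreier theorem is equivalent to the axiom of choice, in ZF (Theorem~\ref{thm:main}), for each index set separately (Theorem~\ref{thm:local}), and in every elementary topos with a natural numbers object (Theorem~\ref{thm:topos}). The analogous theorems for abelian groups and Lie algebras have the same strength in ZF. Theorems~\ref{thm:modules} and~\ref{thm:fields} together settle the question for modules over a well-orderable principal ideal domain: the Schreier property implies AC exactly when the domain is not a field.

Our results leave two questions untouched. Theorems~\ref{thm:modules} and~\ref{thm:algebras} pass through Proposition~\ref{prop:MC}, so they do not determine the strength of these statements in a general topos. Also, Theorem~\ref{thm:fields} concerns only subspaces of spaces which already have a basis. Blass \cite{Bla84} derived AC from the existence of bases for all vector spaces over all fields, and we make no claim about whether a single field suffices for that result.

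\appendix
\section{Proof of Proposition~\ref{prop:model}}\label{appendix}

Sequences of lines without a choice function appear in \cite{vD85}. The technique of adding generic injections over a symmetric model, and then iterating, goes back to Pincus \cite{Pin77}; see also \cite{Kar19}. We use one group throughout, so we need only ordinary symmetric extensions and finite support iterations, as in \cite[Chapters 15 and 16]{Jec03}. The ground model $V$ satisfies ZFC and the continuum hypothesis.

\begin{notation}
Let $\Gamma=\bigoplus_{m\geq1}\Z$, and for $n\geq 0$ let $\Gamma_n$ consist of the $\gamma$ with $\gamma_m=0$ for all $m\leq n$. Suppose that $\Gamma$ acts by automorphisms on a forcing $P$, and let $G$ be generic.
\begin{enumerate}
\item A name is \emph{symmetric} if it is fixed by some $\Gamma_n$ and all names occurring in it are symmetric. The values of the symmetric names form a transitive model $M\supseteq V$ of ZF.
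\item $M_n$ is the class of values of symmetric names fixed by $\Gamma_n$. These classes increase with $n$, and their union is $M$. By the symmetry lemma, any set definable in $M$ from parameters in $M_n$ belongs to $M_n$.
\item The \emph{level} $\ell(z)$ of $z\in M$ is the least $n$ such that $z$ is an element of some finite set belonging to $M_n$.
\end{enumerate}
\end{notation}

Since $\Gamma$ is abelian, it permutes the symmetric names fixed by $\Gamma_n$. Consequently
\begin{equation}\label{eq:level}
p\Vdash\ell(\dot z)=n\quad\text{if and only if}\quad\gamma p\Vdash\ell(\gamma\dot z)=n .
\end{equation}

Let $P_0$ be the forcing of finite partial functions $\{1,2,\dots\}\times\Z\to2$, with the action $(\gamma p)(m,j)=p(m,j+\gamma_m)$. Let $\dot x_m$ be the canonical name for the $m$-th generic subset $x_m$ of $\Z$. Then $\gamma\dot x_m$ names the translate $x_m+\gamma_m$. Put $X_0=\Z$, and $X_m=\{x_m+j\mid j\in\Z\}$ for $m\geq1$. By genericity these are pairwise disjoint lines. The sequence of lines belongs to $M_0$, and $X_m\subseteq M_m$.

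Every forcing below contains $P_0$ as a complete subforcing, compatibly with the action of $\Gamma$.

\begin{definition}
The forcing $P$ is \emph{recurrent} if for every $p\in P$ and $n\geq0$ there is $\gamma\in\Gamma_n$ such that $\gamma_{n+1}\neq0$ and $\gamma p$ is compatible with $p$.
\end{definition}

The forcing $P_0$ is recurrent, since we may translate the $(n+1)$-st row of a condition far from itself.

\begin{lem}\label{lem:level}
If $P$ is recurrent, then every element of $X_m$ has level exactly $m$.
\end{lem}

\begin{proof}
The level is at most $m$. Suppose that a finite set $D\in M_n$ meets $X_{n+1}$. The least element of $D\cap X_{n+1}$ belongs to $M_n$, and hence so does its translate $x_{n+1}$. So some $p$ forces $\dot x_{n+1}=\dot z$ for a name $\dot z$ fixed by $\Gamma_n$. For $\gamma\in\Gamma_n$, the condition $\gamma p$ forces $\dot x_{n+1}+\gamma_{n+1}=\dot z$. It is therefore incompatible with $p$ whenever $\gamma_{n+1}\neq0$, contrary to recurrence.
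\end{proof}

We now describe one step of the iteration. Let $\dot y$ be a symmetric $P$-name, and let $Y$ be the set of values of the names $\gamma\dot y$ for $\gamma\in\Gamma$. In $V[G]$, let $Q$ be the countable forcing of finite injective partial functions $s$ on $Y$ with $s(y)\in X_{\ell(y)}$ for all $y$ in the domain. Since the lines are infinite, $Q$ adds an injection $Y\to\bigcup_mX_m$.

Let $P[\dot y]$ consist of the pairs $(p,\dot s)$ with $p\Vdash\dot s\in\dot Q$, where $\dot s$ is the canonical name built from finitely many pairs $(\gamma\dot y,\dot v)$. Here each $\dot v$ is either some $\delta\dot x_m$ or the check name of an integer. This is a dense part of the two-step iteration $P*\dot Q$, and it is countable if $P$ is. By \eqref{eq:level}, $\Gamma$ acts on it by $\gamma(p,\dot s)=(\gamma p,\gamma\dot s)$.

The proof of the next lemma is a forcing version of Neumann's separation lemma \cite{Neu76}.

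\begin{lem}\label{lem:step}
If $P$ is recurrent, then so is $P[\dot y]$.
\end{lem}

\begin{proof}
We first record a counting fact. A \emph{hitting set} for a family of sets is a set which meets every member. Suppose that the members have size at most $c$, and that the least size $d$ of a hitting set is finite. Then there are at most $c^d$ hitting sets of size $d$. Indeed, a set $W$ of size less than $d$ misses some member, and every hitting set containing $W$ contains one of the at most $c$ elements of that member. Starting from $W=\emptyset$ and repeating this $d$ times gives the bound.

Fix $(p,\dot s)$ and $n$. Levels below are computed in the symmetric extension by $P$. Split $\dot s$ into the part $\dot t$ with values in $X_0\cup\dots\cup X_n$ and the remaining part $\dot r$. Let $\dot Z$ name the finite set consisting of $x_{n+1}$ and both entries of every pair in $r$. By Lemma~\ref{lem:level}, $p$ forces that the entries of $t$ have level at most $n$, and that the elements of $Z$ have level greater than $n$. In particular, $t$ itself is forced to have level at most $n$. It suffices to prove recurrence for a stronger condition, so we may assume that $p$ forces $\dot t$ to belong to a finite set $\dot C$, where $\dot C$ is a symmetric name fixed by $\Gamma_n$.

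Let $G\ni p$ be generic for $P$. Write $t^\gamma$, $r^\gamma$ and $Z^\gamma$ for the values of $\gamma\dot t$, $\gamma\dot r$ and $\gamma\dot Z$, and put
$$\Sigma=\{\gamma\in\Gamma_n\mid\gamma p\in G\},\qquad T=\{(t^\gamma,Z^\gamma)\mid\gamma\in\Sigma\}.$$
The set $T$ has the name which attaches the condition $\gamma p$ to the pair $(\gamma\dot t,\gamma\dot Z)$ for each $\gamma\in\Gamma_n$. This name is fixed by $\Gamma_n$, so $T\in M_n$. For $\gamma\in\Sigma$ we have $t^\gamma\in C$, so only finitely many first coordinates occur in $T$.

We claim that there are $\gamma,\delta\in\Sigma$ with
$$t^\gamma=t^\delta\qquad\text{and}\qquad Z^\gamma\cap Z^\delta=\emptyset .$$
Suppose not. For each first coordinate $u$, any member of the family $\{Z'\mid(u,Z')\in T\}$ is then a finite hitting set for that family. Let $D$ be the union, over all $u$, of the hitting sets of least size for these families. By the counting fact, $D$ is finite. It is definable from $T$, so $D\in M_n$. But $0\in\Sigma$, so $D$ meets $Z^0$, whose elements have level greater than $n$. This contradiction proves the claim.

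For such $\gamma$ and $\delta$, the partial injections $t^\gamma$, $r^\gamma$ and $r^\delta$ have pairwise disjoint sets of entries, by \eqref{eq:level} and the claim. Their union is therefore a condition of $Q$. Some member of $G$ below $\gamma p$ and $\delta p$ forces this, so $\gamma(p,\dot s)$ and $\delta(p,\dot s)$ are compatible. Hence $(\delta-\gamma)(p,\dot s)$ is compatible with $(p,\dot s)$. Finally, $x_{n+1}+\gamma_{n+1}\in Z^\gamma$ and $x_{n+1}+\delta_{n+1}\in Z^\delta$, so $(\delta-\gamma)_{n+1}\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Put $U_n=X_1\times\dots\times X_n$ for $n\geq1$. For $u\in\Z^n$, let $\dot u$ be the canonical name of $(x_1+u_1,\dots,x_n+u_n)$. Call a symmetric $P$-name \emph{basic} if it has the form $\{(\dot u,p)\mid(u,p)\in W\}$ for some $n$ and some $W\subseteq\Z^n\times P$.

Define a finite support iteration $(P_\alpha)_{\alpha\leq\omega_1}$ by $P_{\alpha+1}=P_\alpha[\dot y_\alpha]$, taking unions at limit stages. For $\alpha<\omega_1$ the forcing $P_\alpha$ is countable, so it has at most $\aleph_1$ basic names. By the usual bookkeeping, we arrange that every basic name for every such $P_\alpha$ occurs as some $\dot y_\beta$.

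Each $P_\alpha$ is recurrent. At successor stages this is Lemma~\ref{lem:step}, and at limit stages every condition belongs to an earlier stage. The forcing $P_{\omega_1}$ satisfies the countable chain condition, being a finite support iteration of countable forcings. Let $M$ be its symmetric extension. The generic injections $s_\alpha\colon Y_\alpha\to\bigcup_mX_m$ have symmetric names fixed by $\Gamma$, so the sequence $(s_\alpha)_{\alpha<\omega_1}$ belongs to $M$. We verify the three properties in $M$.

(1) A choice function would belong to some $M_n$. Its value in $X_{n+1}$ would have level at most $n$, contrary to Lemma~\ref{lem:level}.

(2) For each $n\geq1$, choose in $V$ a stage $\alpha(n)$ at which $\dot y_{\alpha(n)}$ names $\{(x_1,\dots,x_n)\}$. Then $Y_{\alpha(n)}$ is the set of singleton subsets of $U_n$. At that stage, each singleton has level at most $n$. Its level is not smaller, by projection to $X_n$ and Lemma~\ref{lem:level}. So the maps $s_{\alpha(n)}$ give a sequence of injections $U_n\to X_n$.

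(3) First let $S\in M$ be a subset of $U_n$, with a symmetric name $\dot S$ fixed by $\Gamma_m$, where $m\geq n$. By the countable chain condition, there is $\alpha<\omega_1$ such that, for each $u\in\Z^n$, some maximal antichain deciding $\dot u\in\dot S$ lies in $P_\alpha$. The name
$$\{(\dot u,p)\mid u\in\Z^n,\ p\in P_\alpha,\ p\Vdash\dot u\in\dot S\}$$
is fixed by $\Gamma_m$, so it is basic, and its value is $S$. Hence $S\in Y_\beta$ for some $\beta$. Sending $S$ to $(\beta,s_\beta(S))$, for the least such $\beta$, defines in $M$ an injection
$$\sigma\colon\bigcup_{n\geq1}\mathcal P(U_n)\longrightarrow\omega_1\times\bigcup_mX_m .$$

Now let $A\in M$ be arbitrary. In $V$, enumerate the names occurring in a symmetric name for $A$ as $(\dot z_\xi)_{\xi<\mu}$, and choose $n(\xi)\geq1$ such that $\Gamma_{n(\xi)}$ fixes $\dot z_\xi$. Let $f_\xi$ be the function on $U_{n(\xi)}$ which sends $(x_m+\gamma_m)_{1\leq m\leq n(\xi)}$ to the value of $\gamma\dot z_\xi$. It is well defined because $\Gamma_{n(\xi)}$ fixes $\dot z_\xi$. Its canonical name is symmetric and fixed by $\Gamma$, so the sequence $(f_\xi)_{\xi<\mu}$ belongs to $M$.

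Every $z\in A$ lies in the image of some $f_\xi$. Taking the least such $\xi$, send $z$ to $\big(\xi,\sigma(f_\xi^{-1}\{z\})\big)$. This is an injection $A\to\mu\times\omega_1\times\bigcup_mX_m$ in $M$. Since $\mu\times\omega_1$ is in bijection with an ordinal, (3) follows.
\end{proof}

\end{document}
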